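\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\agr}{\operatorname{agr}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Ent}{\operatorname{Ent}}

\title{Low Acceptance Agreement up to the Top via Witness Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kaufman and Pham recently showed that one-sided spectral expansion gives an agreement theorem on the top faces of a complex, provided the test almost always accepts. We prove agreement theorems on top faces when the test accepts with small probability, with no topological assumption.

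Our main result concerns the bases of an arbitrary rank-$k$ matroid, tested through $h$-element independent sets. If the test accepts with probability $\varepsilon>\rho=h/k$, then one global function explains a fraction $(\varepsilon-\rho)/(1-\rho)-\xi$ of the bases, up to $\xi^{-O(1)}k/h$ errors on each. The threshold, the trade-off and the factor $k/h$ are all sharp. For general one-sided expanders, including sparse ones, we obtain the corresponding global conclusion for acceptance above $(1+\lambda)/2$, where $\lambda$ bounds the second eigenvalue of the test. For all acceptance above $\lambda$ we obtain it in links of small faces. Finally, we prove a three-query agreement theorem for arbitrary distributions on sets, whose only parameter is a mutual information. It gives every matroid a test with exponentially small soundness error.
\end{abstract}

\section{Introduction}

An agreement theorem explains the local consistency of a table of partial assignments by a global assignment. Each set in a family carries an assignment, and the test compares two sets on a common subset. In the \emph{high acceptance} regime the test almost always accepts, and the global assignment should explain almost the whole table. In the \emph{low acceptance} regime the test accepts with a small probability, and the global assignment should explain a comparable part of the table. The second regime is the one needed for PCPs with small soundness error.

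The high acceptance regime is governed by spectral expansion. Following~\cite{DS14,DK17,DD19}, Kaufman and Pham~\cite{KP26} proved that spectral gaps in links of singletons suffice, even for assignments to top faces. Their main example is the family of bases of any matroid. The low acceptance regime is understood for the complete complex~\cite{DG08,IKW12,DS14,DL17}, for complexes with a strong $\ell_\infty$ form of expansion~\cite{DH24}, and for low skeleta of complexes with swap coboundary expansion~\cite{DD24,BM24,BLM24,DDL24,OS25,DOV26}. Spectral expansion alone cannot suffice in general: a connected double cover yields a table which passes with probability $1/2$ and has no global explanation~\cite{DD24,BM24}.

In this paper we ask how much one-sided spectral expansion does give at low acceptance, on top faces. For matroids it gives a complete two-query theorem. For general expanders it gives a global theorem essentially down to the barrier posed by double covers, and a local theorem below that barrier. We describe the results here and state them in Section~\ref{subsec:statements}.

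\paragraph{Agreement tests and acceptance.}
Let $\mu$ be a distribution on $k$-element subsets of a finite set $V$. A table $F$ assigns a function $F_K:K\to\Sigma$ to each $K$ in the support, where $\Sigma$ is any finite alphabet. The $(k,h)$ test samples $K\sim\mu$, a uniform $h$-subset $H\subset K$, and $K'\sim\mu$ conditioned on containing $H$. Put $\rho=h/k$ and
\[
 \acc_h(F)=\Prob[F_K|_H=F_{K'}|_H],\qquad
 \agr_r(F)=\max_{g:V\to\Sigma}\Prob_K[d(F_K,g)\le r],
\]
where $d(F_K,g)$ counts the elements of $K$ on which $F_K$ and $g$ differ. Exact agreement is the case $r=0$. It is too much to ask at low acceptance, since the test often misses a few corrupted labels. The natural substitute is a number of errors which, for fixed $\rho$, does not grow with $k$.

\paragraph{Full bases of arbitrary matroids.}
For the uniform distribution on the bases of any matroid, we prove
\[
 \acc_h(F)\le\rho+(1-\rho)\agr_r(F)+\xi,\qquad r=O\bigl(\xi^{-18}/\rho\bigr).
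\]
Partition matroids show that neither the threshold $\rho$ nor the linear trade-off can be improved. To our knowledge, no low acceptance theorem was known for general matroids; the theorem of Dikstein and Hopkins~\cite{DH24} covers special cases such as the full linear matroid. We have not found the sharp trade-off in the literature even for the complete complex. There, Dinur and Goldenberg~\cite{DG08} treat acceptance $k^{-c}$ with a number of errors that grows with $k$. Bhangale, Khot and Minzer~\cite{BKM23} obtain a bounded number of errors when $k$ is proportional to $|V|$.

\paragraph{Low acceptance agreement from one-sided spectral expansion.}
Suppose the walk $K\to H\to K'$ has second eigenvalue at most $\lambda$, both globally and in links of singletons. We show that the majority function explains the table as soon as the acceptance exceeds $(1+\lambda)/2$. This applies to sparse simplicial and Grassmannian complexes, and by the double cover example the constant $1/2$ cannot be lowered. If the eigenvalue bound also holds in links of faces of size $O(\log(1/\xi))$, then any acceptance above $\lambda+O(\xi)$ is explained in such links. This conclusion is analogous to the zoom-ins of the Grassmann test~\cite{DKKMS18}.

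\paragraph{Exponentially small soundness with three queries.}
To go below $\rho$ we add a third query, following the Z-test of Impagliazzo, Kabanets and Wigderson~\cite{IKW12}. Dinur and Livni Navon~\cite{DL17} proved exponentially small soundness for this test on the complete complex. We give a short entropy argument which applies to every distribution $\mu$, and which loses only the mutual information between two disjoint pieces of a random top face. It yields exponentially small soundness on all matroids and on spectrally independent spin systems. On the complete complex it yields $O(\log(2/\varepsilon))$ errors at acceptance $\varepsilon$.

The mutual information is large on bounded-degree complexes, so the three-query theorem says nothing about them. For such complexes our conclusions below acceptance $(1+\lambda)/2$ concern lists or links, and not a single global function.

\subsection{Setup and statements of results}\label{subsec:statements}

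A \emph{face} is a subset of a set in the support of $\mu$. For a face $T$, let $\mu_T$ be $\mu$ conditioned on $T\subseteq K$. For $|T|\le h$, the \emph{walk in the link of $T$} is the step $K\to H\to K'$ conditioned on $T\subseteq H$. It is reversible with respect to $\mu_T$.

We call $\mu$ \emph{log-concave} if the polynomial $\sum_K\mu(K)\prod_{x\in K}z_x$ is log-concave on the positive orthant. The uniform distribution on the bases of a matroid is log-concave~\cite{ALOV19,BH20}.

\begin{thm}[Main theorem]\label{thm:main}
There is an absolute constant $C$ such that, for every log-concave $\mu$, all $1\le h<k$ and $0<\xi<1$, and every table $F$,
\[
 \acc_h(F)\le\rho+(1-\rho)\agr_r(F)+\xi,\qquad r=C\xi^{-18}/\rho.
\]
\end{thm}

We have not tried to optimize the exponent $18$. The next two theorems need only eigenvalue bounds. On a one-sided local spectral expander these hold with $\lambda=O(\rho)$; see Section~\ref{subsec:spectral}.

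\begin{thm}[Acceptance above one half; see Theorem~\ref{thm:lists}]\label{thm:half}
Suppose the walks in the links of $\varnothing$ and of all singletons have second eigenvalue at most $\lambda$. If $\xi>0$ and $\acc_h(F)\ge(1+\lambda)/2+\xi$, then the coordinatewise majority function $g$ satisfies
\[
 \Prob_K\Bigl[d(F_K,g)<\frac{40}{\rho\xi^2}\Bigr]\ge\frac{\acc_h(F)-\lambda-\xi}{1-\lambda}.
\]
\end{thm}

To measure agreement in small links, define
\[
 \loc_{t,r}(F)=\Ex_K\max_{T,g}\ \Prob_{K'\sim\mu_T}[d(F_{K'},g)\le r],
\]
where the maximum is over $T\subseteq K$ with $|T|\le t$ and over $g$ with $d(F_K,g)\le r$.

\begin{thm}[Agreement in small links]\label{thm:links}
Let $0<\xi\le1/2$ and $t=\lceil\log_2(1/\xi)\rceil$. Suppose the walks in the links of all faces of size at most $\min(h,t+1)$ have second eigenvalue at most $\lambda$. Then
\[
 \acc_h(F)\le\lambda+(1-\lambda)\loc_{t,2r}(F)+12\xi,\qquad r=\xi^{-6}/\rho.
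\]
\end{thm}

\begin{thm}[Three queries; see Theorem~\ref{thm:Z}]\label{thm:three}
There is an absolute constant $c>0$ with the following property. Let $\mu$ be log-concave, let $0<\delta\le1$, and let $e^{-c\delta^2k}\le\varepsilon\le1/2$. There is a three-query test, depending only on $\mu,\delta,\varepsilon$, which always accepts the restrictions of a global function, and such that every table accepted with probability at least $\varepsilon$ has $\agr_{\delta k}(F)\ge\varepsilon^{31}$.
\end{thm}

\subsection{On the witness splitting technique}

The acceptance probability is the value at the constant function $1$ of a quadratic form $Q$. Spectral expansion bounds $Q(f)/\|f\|^2$ by $\lambda$ plus the density of the support of $f$. Hence large acceptance cannot be carried by functions of small support.

We cut a function into pieces according to a random \emph{witness}: an element $x\in K$ together with a minority label $s=F_K(x)$. Faces with few witnesses form a separate piece. The piece for $(x,s)$ is viewed in the link of $x$, where its support has density at most $1/2$. Square roots of witness probabilities, and the comparison between witnesses in $K$ and witnesses in $H$, come from~\cite{KP26}, where they enter a Poincar\'e inequality. Our observation is that the splitting is an approximate \emph{isometry} for $Q$, on all functions at once.

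An isometry can be iterated, and it can be run backwards. Iterating it halves the density at each step, so after $\log_2(1/\xi)$ steps the remaining pieces carry no acceptance beyond $\lambda+O(\xi)$. This proves Theorem~\ref{thm:links}. For a matroid, conditioning on a few elements changes the marginals very little. It follows that two pieces which share a face usually decode to nearby global functions. We cluster these functions and run the isometry backwards to remove the conditioning, which proves Theorem~\ref{thm:main}.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:splitting} develops witness splitting and proves Theorems~\ref{thm:half} and~\ref{thm:links}. Section~\ref{sec:matroids} proves the main theorem and its sharpness. Section~\ref{sec:three}, which does not use witness splitting, treats three queries.

\section{Preliminaries}\label{sec:prelim}

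Write $p(T)=\Prob[T\subseteq K]$ and $p(x)=p(\{x\})$. Norms of functions are $L^2$ norms for the relevant probability measure. Eigenvalue bounds $\lambda$ lie in $[0,1]$. We omit the subscript of $\acc_h$ when $h$ is fixed.

\subsection{The agreement form}\label{subsec:form}

Our basic lemma holds in the general setting of~\cite{KP26}. There $H\subseteq K$ is drawn by any rule such that, for some $\rho>0$,
\begin{equation}\label{eq:sampling}
 \Prob[x\in H\mid K]=\rho\quad(x\in K),\qquad
 \Var(|E\cap H|\mid K)\le\rho|E|\quad(E\subseteq K),
\end{equation}
and $K'$ is an independent copy of $K$ given $H$. Uniform subsets satisfy~\eqref{eq:sampling}. So do uniform subspaces in a down-closed Grassmannian poset, with projective or affine points as elements~\cite[Section 1.1]{KP26}.

For a real or vector-valued function $f(K,H)$, define
\[
 Q(f)=\Ex\bigl[\langle f(K,H),f(K',H)\rangle\one_{F_K|_H=F_{K'}|_H}\bigr]
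 =\Ex_H\sum_{\sigma\in\Sigma^H}\bigl\|\Ex[f\one_{F_K|_H=\sigma}\mid H]\bigr\|^2.
\]
Thus $\sqrt Q$ is a seminorm, $Q(f)\le\|f\|^2$, and $Q(1)=\acc(F)$. On nonnegative functions $Q$ is monotone. Let $Q_T$ be the same form conditioned on $T\subseteq H$.

\begin{claim}\label{claim:support}
If the walk has second eigenvalue at most $\lambda$, then every $f=f(K)\ge0$ satisfies
\[
 Q(f)\le\lambda\|f\|^2+(1-\lambda)(\Ex f)^2
 \le\bigl(\lambda+(1-\lambda)\mu(\supp f)\bigr)\|f\|^2.
\]
The same holds in each link.
\end{claim}
\begin{proof}
Use $Q(f)\le\Ex[f(K)f(K')]$, the eigenvalue bound, and Cauchy--Schwarz.
\end{proof}

\subsection{Local spectral expansion and log-concavity}\label{subsec:spectral}

In a simplicial complex, let $\alpha_i\in[0,1)$ bound the second eigenvalue of the non-lazy walk on the elements of the link of every $i$-element face. Put $\beta_j=\prod_{i=0}^j\frac{1-\alpha_i}{1+\alpha_i}$. By~\cite[Fact A.8 and Theorem A.9]{CLV21}, the walk $K\to H\to K'$ has second eigenvalue at most
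\[
 \frac{1+\sum_{j=0}^{h-2}\beta_j}{1+\sum_{j=0}^{k-2}\beta_j}.
\]
If all $\alpha_i\le1/2$ and $\sum_i\alpha_i\le A$, then $e^{-3A}\le\beta_j\le1$. So we may take $\lambda=e^{3A}\rho$ in every link.

Links of a log-concave distribution are log-concave, and for such a distribution all $\alpha_i$ may be taken to be $0$~\cite{ALOV19}. Hence $\lambda=\rho$ is valid in every link. For $Y\subseteq V$ and a face $T$, write
\[
 |Y|_T=\Ex_{K\sim\mu_T}|(K\setminus T)\cap Y|.
\]
The case of two singletons in part (b) below is due to Huh, Schr\"oter and Wang~\cite{HSW22}.

\begin{lem}\label{lem:lc}
Let $\mu$ be log-concave, let $T$ be a face, and let $Y\subseteq V$.
\begin{enumerate}
\item[(a)] $\mu_T(|K\cap Y|\le a)\le2^ae^{-|Y|_T/2}$ for every $a$.
\item[(b)] $p(T\cup T')\le2^{|T||T'|}p(T)p(T')$ for every face $T'$ disjoint from $T$.
\item[(c)] $\bigl|\sqrt{|Y|_T}-\sqrt{|Y|_\varnothing}\bigr|\le|T|$.
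\item[(d)] $\acc_h(F)\le\rho+(1-\rho)\acc_{h'}(F)$ for $1\le h'\le h$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $G$ be the generating polynomial. The tangent plane of $\ln G$ at the all-ones vector gives $\ln G(z)\le\sum_xp(x)(z_x-1)$. Take $z=1/2$ on $Y$ and $z=1$ elsewhere, and apply Markov's inequality. The same argument in the link of $T$ proves (a).

The negative Hessian $B$ of $\ln G$ at the all-ones vector is positive semidefinite. Its entries are $B_{xx}=p(x)^2$ and $B_{xy}=p(x)p(y)-p(\{x,y\})$. Hence $|B_{xy}|\le p(x)p(y)$, so conditioning on one element at most doubles the marginal of another. Applying this repeatedly in links proves (b). Next,
\[
 \one_Y^{\mathsf T}B\one_Y=|Y|_\varnothing-\Var|K\cap Y|\le|Y|_\varnothing,\qquad
 (B\one_Y)_x=p(x)\bigl(|Y|_\varnothing-|Y|_{\{x\}}\bigr).
\]
Cauchy--Schwarz for $B$ gives $\bigl||Y|_\varnothing-|Y|_{\{x\}}\bigr|\le\sqrt{|Y|_\varnothing}$. This is (c) for a singleton, and the general case follows by induction in links.

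For (d), let $H'$ be a uniform $h'$-subset of $H$. Given $H'$, the pair $(K,K')$ is a step of the walk in its link. Apply the eigenvalue bound to the indicator of each event $F_K|_{H'}=\sigma$ and sum over $\sigma$. The conditional probability of agreement on $H'$ is then at most $\rho+(1-\rho)\sum_\sigma\mu_{H'}(F_K|_{H'}=\sigma)^2$. Now average over $H'$.
\end{proof}

\section{Agreement from witness splitting}\label{sec:splitting}

\subsection{The splitting lemma}

Assume~\eqref{eq:sampling}. Fix $r>0$ and a set $\mathcal E\subseteq V\times\Sigma$ of \emph{witnesses}. Let $m_K$ be the number of $x\in K$ with $(x,F_K(x))\in\mathcal E$. Put $\theta(m)=\frac\pi2\min(m/r,1)$ and define
\[
 \phi_\bot(K)=\cos\theta(m_K),\qquad
 \phi_{x,s}(K)=\one_{x\in K,\,F_K(x)=s}\,\frac{\sin\theta(m_K)}{\sqrt{m_K}}\quad\text{for }(x,s)\in\mathcal E.
\]
Throughout, $0/0$ is read as $0$. We have
\begin{equation}\label{eq:amplitudes}
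 \phi_\bot^2+\sum_{(x,s)\in\mathcal E}\phi_{x,s}^2=1,\qquad
 \phi_{x,s}^2\le\frac2r,\qquad
 \phi_\bot(K)=0\ \text{ if }m_K\ge r.
\end{equation}

\begin{lem}[Witness splitting]\label{lem:split}
For every real function $f=f(K)$,
\[
 \Bigl|Q(f\phi_\bot)+\sum_{(x,s)\in\mathcal E}p(x)\,Q_{\{x\}}(f\phi_{x,s})-Q(f)\Bigr|
 \le\frac{2\pi}{\sqrt{\rho r}}\,\|f\|^2.
\]
\end{lem}
\begin{proof}
Write $m=m_K$. Let $Z$ be the number of $x\in H$ with $(x,F_K(x))\in\mathcal E$, and put $z=Z/\rho$. Define two vectors in the plane,
\[
 a(K,H)=\bigl(\cos\theta(m),\ \sqrt{z/m}\,\sin\theta(m)\bigr),\qquad
 b(K,H)=\bigl(\cos\theta(z),\ \sin\theta(z)\bigr).
\]
When the test accepts, $K$ and $K'$ have the same witnesses in $H$. Hence they have the same unit vector $b$, and $Q(fb)=Q(f)$. Also, on acceptance,
\[
 \frac1\rho\sum_{(x,s)\in\mathcal E,\ x\in H}\phi_{x,s}(K)\phi_{x,s}(K')
 =z\,\frac{\sin\theta(m_K)\sin\theta(m_{K'})}{\sqrt{m_Km_{K'}}}.
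\]
Since $\Prob[x\in H]=\rho\,p(x)$, this shows that
\[
 Q(fa)=Q(f\phi_\bot)+\sum_{(x,s)\in\mathcal E}p(x)\,Q_{\{x\}}(f\phi_{x,s}).
\]

We now compare $a$ and $b$. They coincide if $m=0$. Otherwise put $m^*=\max(m,r)$. Considering the cases $m<r$ and $m\ge r$ separately gives
\[
 |\theta(m)-\theta(z)|\le\frac\pi2\cdot\frac{|z-m|}{m^*},\qquad
 \sin\theta(m)\,\bigl|\sqrt{z/m}-1\bigr|\le\sin\theta(m)\,\frac{|z-m|}m\le\frac\pi2\cdot\frac{|z-m|}{m^*}.
\]
Thus $\|a-b\|\le\pi|z-m|/m^*$. By~\eqref{eq:sampling}, $\Ex[(z-m)^2\mid K]\le m/\rho$, so $\Ex[\|a-b\|^2\mid K]\le\pi^2/(\rho r)$. The triangle inequality for $\sqrt Q$ now gives
\[
 \bigl|\sqrt{Q(fa)}-\sqrt{Q(fb)}\bigr|\le\frac\pi{\sqrt{\rho r}}\|f\|.
\]
Both square roots are at most $\|f\|$, because $\Ex[\|a\|^2\mid K]=1=\|b\|^2$. The lemma follows.
\end{proof}

\subsection{Lists and acceptance above one half}

One application of the lemma already gives a global statement.

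\begin{thm}\label{thm:lists}
Assume~\eqref{eq:sampling}, and suppose the walks in the links of $\varnothing$ and of all singletons have second eigenvalue at most $\lambda$. Fix $\ell\ge1$ and $r>0$. Let $L(x)$ consist of the $\ell$ most frequent values of $F_K(x)$ under $\mu_{\{x\}}$ (all of $\Sigma$ if $|\Sigma|\le\ell$). Let $\alpha$ be the probability that fewer than $r$ elements $x\in K$ have $F_K(x)\notin L(x)$. Then
\[
 \acc(F)\le\lambda+(1-\lambda)\max\Bigl\{\alpha,\frac1{\ell+1}\Bigr\}+\frac{2\pi}{\sqrt{\rho r}}.
\]
\end{thm}
\begin{proof}
Apply Lemma~\ref{lem:split} to $f=1$ with $\mathcal E=\{(x,s):s\notin L(x)\}$. The support of $\phi_\bot$ has measure $\alpha$. The support of $\phi_{x,s}$ has $\mu_{\{x\}}$-measure at most $1/(\ell+1)$. Bound each term by Claim~\ref{claim:support}. The squared norms, weighted by $p(x)$ for the terms in links, sum to $1$ by~\eqref{eq:amplitudes}.
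\end{proof}

Theorem~\ref{thm:half} is the case $\ell=1$ and $r=40/(\rho\xi^2)$.

\subsection{Iterated splitting}\label{subsec:tree}

We return to simplicial complexes. Fix $0<\xi\le1/2$ and put
\[
 t=\lceil\log_2(1/\xi)\rceil\le1/\xi,\qquad r=\xi^{-6}/\rho.
\]
Assume that $h\ge2t+2$, and that the walks in links of faces of size at most $t+1$ have second eigenvalue at most $\lambda\le1-\xi$. In the link of a face of size $j\le t$, condition~\eqref{eq:sampling} holds with $\rho_j=(h-j)/(k-j)\ge\rho/2$.

We build a tree of depth $t+1$. A node of depth $j$ is a sequence $\omega=((x_1,s_1),\dots,(x_j,s_j))$ such that $T_\omega=\{x_1,\dots,x_j\}$ is a face of size $j$. We write $p_\omega,\mu_\omega,Q_\omega,\Ex_\omega,\|\cdot\|_\omega$ for the quantities associated with this face. Let
\[
 S_\omega=\{K\supseteq T_\omega:F_K(x_i)=s_i\text{ for all }i\},\qquad d_\omega=\mu_\omega(S_\omega).
\]
The root is the empty sequence. The children of a node $\omega$ of depth at most $t$ are its extensions by the pairs in
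\[
 \mathcal E_\omega=\bigl\{(x,s):x\notin T_\omega,\ T_\omega\cup\{x\}\text{ is a face},\ d_{\omega,(x,s)}\le(d_\omega+\xi)/2\bigr\}.
\]
Define $g_\omega:V\to\Sigma$ by $g_\omega(x_i)=s_i$, and for other $x$ by a label $s$ maximizing $d_{\omega,(x,s)}$. The label is arbitrary if $T_\omega\cup\{x\}$ is not a face.

Let $\phi^\omega_\bot$ and $\phi^\omega_{x,s}$ be the functions of Lemma~\ref{lem:split} for $\mathcal E_\omega$. Starting from $w=1$ at the root, set
\[
 w_{\omega,(x,s)}=w_\omega\phi^\omega_{x,s},\qquad u_\omega=w_\omega\phi^\omega_\bot.
\]
Both $w_\omega$ and $u_\omega$ vanish outside $S_\omega$. Let $\mathcal S$ be the set of nodes of depth at most $t$, and $\mathcal D$ the set of nodes of depth $t+1$. By~\eqref{eq:amplitudes}, each $K$ defines a random descent through the tree. It stops at $\omega\in\mathcal S$ with probability $u_\omega(K)^2$, and reaches $\omega\in\mathcal D$ with probability $w_\omega(K)^2$. Each step selects any given element with probability at most $2/r$. In particular,
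\begin{equation}\label{eq:mass}
 \sum_{\omega\in\mathcal S}p_\omega\|u_\omega\|_\omega^2+\sum_{\omega\in\mathcal D}p_\omega\|w_\omega\|_\omega^2=1.
\end{equation}

\begin{lem}\label{lem:tree}
The tree has the following properties.
\begin{enumerate}
\item[(a)] For every $f=f(K)$,
\[
 \Bigl|Q(f)-\sum_{\omega\in\mathcal S}p_\omega Q_\omega(fu_\omega)-\sum_{\omega\in\mathcal D}p_\omega Q_\omega(fw_\omega)\Bigr|\le9\xi\|f\|^2.
\]
\item[(b)] For $\omega\in\mathcal D$, we have $Q_\omega(w_\omega)\le(\lambda+2\xi)\|w_\omega\|_\omega^2$.
\item[(c)] For $\omega\in\mathcal S$, let $v_\omega$ equal $u_\omega$ on the faces $K$ with
\[
 u_\omega(K)\le\|u_\omega\|_\omega/\xi\quad\text{and}\quad d(F_K,g_\omega)\le2r,
\]
and let $v_\omega=0$ elsewhere. Then $\mu_\omega(\supp(u_\omega-v_\omega))\le2\xi^2$.
\end{enumerate}
\end{lem}
\begin{proof}
For (a), apply Lemma~\ref{lem:split} to $fw_\omega$ in the link of $T_\omega$, for each $\omega\in\mathcal S$. The labels on $T_\omega$ are constant on $S_\omega$, so they do not affect acceptance. At each depth, $\sum_\omega p_\omega\|fw_\omega\|_\omega^2\le\|f\|^2$. The total error is therefore at most $(t+1)\,2\pi\sqrt2\,\xi^3\|f\|^2\le9\xi\|f\|^2$.

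By induction, a node of depth $j$ has $d_\omega\le2^{-j}+\xi$. So $d_\omega\le2\xi$ on $\mathcal D$, and (b) follows from Claim~\ref{claim:support}.

For (c), fix $\omega$ of depth $j\le t$ and write $T=T_\omega$. Let $Y$ be the set of $x\notin T$ with $\mu_{T\cup\{x\}}(S_\omega)>d_\omega+\xi$. If $x\notin T\cup Y$ and $s\ne g_\omega(x)$, then
\[
 d_{\omega,(x,s)}\le\tfrac12\mu_{T\cup\{x\}}(S_\omega)\le\tfrac12(d_\omega+\xi),
\]
so $(x,s)$ is a witness. Hence $d(F_K,g_\omega)<r+N$ on the support of $u_\omega$, where $N=|K\cap Y|$.

We bound $y=\Ex_\omega N$, working under $\mu_T$. By the definition of $Y$, the covariance of $N$ and $\one_{S_\omega}$ is at least $\xi y$. The eigenvalue bound and~\eqref{eq:sampling} give
\[
 \xi\Var N\le(1-\lambda)\Var N\le\Ex\Var(N\mid H)\le\Ex\bigl(N-|H\cap Y|/\rho_j\bigr)^2\le2y/\rho.
\]
Thus $\xi^2y^2\le\frac14\Var N\le y/(2\xi\rho)$, and $y\le1/(2\xi^3\rho)$. By Markov's inequality, the events $N>r$ and $u_\omega>\|u_\omega\|_\omega/\xi$ each have probability at most $\xi^2$.
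\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
The statement is trivial if $\lambda>1-\xi$. It is also trivial if $h<2t+2$, since then $k\le r$. So we may use the tree. By Lemma~\ref{lem:tree}(c) and Cauchy--Schwarz, $\Ex_\omega(u_\omega-v_\omega)\le\sqrt2\,\xi\|u_\omega\|_\omega$. Claim~\ref{claim:support} then gives
\[
 Q_\omega(u_\omega)\le(\lambda+3\xi)\|u_\omega\|_\omega^2+(1-\lambda)(\Ex_\omega v_\omega)^2.
\]
Combining this with~\eqref{eq:mass} and parts (a) and (b) of the lemma,
\[
 \acc(F)\le\lambda+12\xi+(1-\lambda)\sum_{\omega\in\mathcal S}p_\omega(\Ex_\omega v_\omega)^2.
\]
By Cauchy--Schwarz the last sum is at most $\Ex_K\sum_\omega v_\omega(K)^2\mu_\omega(\supp v_\omega)$. Whenever $v_\omega(K)>0$, the pair $(T_\omega,g_\omega)$ is admissible for $K$ in the definition of $\loc_{t,2r}$. Since $\sum_\omega v_\omega(K)^2\le1$, the sum is at most $\loc_{t,2r}(F)$.
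\end{proof}

\section{Full bases of matroids}\label{sec:matroids}

\subsection{Proof of the main theorem}

Throughout this subsection $\mu$ is log-concave, $0<\xi\le1/2$, and implicit constants are absolute. We first treat small $\rho$.

\begin{thm}\label{thm:small-rho}
If $\rho\le\xi^2$, then $\acc(F)\le\agr_R(F)+O(\xi)$ for some $R=O(\xi^{-16}/\rho)$.
\end{thm}

We may assume $h\ge2t+2$, as otherwise $k\le r$. Build the tree of Section~\ref{subsec:tree} with $\lambda=\rho\le\xi^2$. From now on, sums over $\omega$ range over $\mathcal S$. Define
\[
 \dist(g,g')=\sum_{x\in V}p(x)\one_{g(x)\ne g'(x)}.
\]
The following claim is where log-concavity excludes the behavior of covers.

\begin{claim}\label{claim:close}
The pairs $(\omega,\omega')$ with $\dist(g_\omega,g_{\omega'})>64r$ contribute at most $3\xi^4$ to the sum $\sum_{\omega,\omega'}\Ex_K[v_\omega^2v_{\omega'}^2]$.
\end{claim}
\begin{proof}
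Fix $K$ and run two independent descents. Given that the first stops at $\omega$, the second selects an element of $T_\omega$ within $t$ steps with probability at most $2t^2/r\le2\xi^4$. This bounds the contribution of all pairs with $T_\omega\cap T_{\omega'}\ne\varnothing$.

Now suppose the two faces are disjoint and their union $U$ is a face. Let $Y=\{x:g_\omega(x)\ne g_{\omega'}(x)\}$, and suppose $|Y|_\varnothing>64r$. Since $t\le\sqrt r$, Lemma~\ref{lem:lc}(c) gives $|Y|_U\ge(8\sqrt r-2t)^2\ge36r$. If $v_\omega(K)v_{\omega'}(K)>0$, then $U\subseteq K$, and both functions are within $2r$ of $F_K$, so $|K\cap Y|\le4r$. Using the upper bound on $v_\omega$ and Lemma~\ref{lem:lc}(a),(b),
\[
 \Ex_K[v_\omega^2v_{\omega'}^2]\le\xi^{-4}\|u_\omega\|_\omega^2\|u_{\omega'}\|_{\omega'}^2\cdot2^{t^2}p_\omega p_{\omega'}\cdot2^{4r}e^{-18r}.
\]
By~\eqref{eq:mass}, these terms sum to at most $\xi^{-4}e^{-14r}\le\xi^4$.
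\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small-rho}]
By Lemma~\ref{lem:tree}(c) and Claim~\ref{claim:support}, $Q_\omega(u_\omega-v_\omega)\le3\xi^2\|u_\omega\|_\omega^2$. The triangle inequality for $\sqrt{Q_\omega}$ and Lemma~\ref{lem:tree}(a),(b) therefore give
\begin{equation}\label{eq:forward}
 \acc(F)\le\sum_\omega p_\omega Q_\omega(v_\omega)+O(\xi).
\end{equation}

\emph{Clustering.} We group the functions $g_\omega$ by their values on random coordinates, as in bit sampling~\cite{IM98}. Put $M=64r/\xi^4$. Let $\Lambda\subseteq V$ contain each $x$ independently with probability $1-e^{-p(x)/M}$, and let $c(\omega)=g_\omega|_\Lambda$. Then
\begin{equation}\label{eq:hash}
 \Prob_\Lambda[c(\omega)=c(\omega')]=e^{-\dist(g_\omega,g_{\omega'})/M}.
\end{equation}
Put $a(K)=\sum_\omega v_\omega(K)^2$ and $a^+=\max(a,\xi^2)$. For each $c\in\Sigma^\Lambda$, define
\[
 f_c=\frac1{a^+}\sum_{\omega:\,c(\omega)=c}v_\omega^2,
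\]
so that $\sum_cf_c\le1$. We check that $f_{c(\omega)}$ is close to $1$ where $v_\omega$ has its mass. Let
\[
 \eta=\sum_\omega p_\omega\|(1-f_{c(\omega)})v_\omega\|_\omega^2.
\]
Since $0\le f_c\le1$,
\[
 \eta\le\Ex_K\sum_\omega v_\omega^2(1-f_{c(\omega)})
 =\Ex_K\Bigl[\frac{a(a^+-a)}{a^+}+\frac1{a^+}\sum_{c(\omega)\ne c(\omega')}v_\omega^2v_{\omega'}^2\Bigr].
\]
The first term is at most $\xi^2$. By~\eqref{eq:hash}, a pair at distance at most $64r$ is separated with probability at most $\xi^4$. Together with Claim~\ref{claim:close}, this gives $\Ex_\Lambda\eta\le\xi^2+\xi^{-2}\cdot4\xi^4=5\xi^2$.

\emph{Removing the conditioning.} Fix $\Lambda$. Apply Lemma~\ref{lem:tree}(a) to each $f_c$, keeping only the terms with $c(\omega)=c$. Since $\sum_c\|f_c\|^2\le1$ and $v_\omega\le u_\omega$,
\[
 \sum_cQ(f_c)\ge\sum_\omega p_\omega Q_\omega(f_{c(\omega)}v_\omega)-9\xi
 \ge\sum_\omega p_\omega Q_\omega(v_\omega)-2\sqrt\eta-9\xi.
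\]
The second step uses $Q_\omega(fv)\ge Q_\omega(v)-2\|v\|_\omega\|(1-f)v\|_\omega$ and Cauchy--Schwarz over $\omega$. On the other hand, Claim~\ref{claim:support} gives $\sum_cQ(f_c)\le\xi^2+\sum_c(\Ex f_c)^2$. Put $q_\omega=\Ex_K[v_\omega^2/a^+]$, so that $\sum_\omega q_\omega\le1$. Averaging over $\Lambda$ and using~\eqref{eq:forward} and~\eqref{eq:hash},
\[
 \sum_{\omega,\omega'}q_\omega q_{\omega'}e^{-\dist(g_\omega,g_{\omega'})/M}\ge\acc(F)-O(\xi).
\]
Since $e^{-1/\xi}\le\xi$, there is a function $g$, one of the $g_{\omega'}$, such that
\begin{equation}\label{eq:near}
 \sum_{\omega\in\mathcal N}q_\omega\ge\acc(F)-O(\xi),\qquad
 \mathcal N=\{\omega:\dist(g_\omega,g)\le M/\xi\}.
\end{equation}

\emph{Returning to the faces.} Let $\omega\in\mathcal N$ and $Y=\{x:g_\omega(x)\ne g(x)\}$. By Lemma~\ref{lem:lc}(c),
\[
 \Ex_\omega|K\cap Y|\le t+\bigl(\sqrt{M/\xi}+t\bigr)^2\le5M/\xi.
\]
So the faces with $|K\cap Y|>5M/\xi^6$ have $\mu_\omega$-measure at most $\xi^5$. As $v_\omega^2/a^+\le\xi^{-4}\|u_\omega\|_\omega^2$, they contribute at most $\xi p_\omega\|u_\omega\|_\omega^2$ to $q_\omega$. By~\eqref{eq:mass}, these contributions total at most $\xi$. Every other face in the support of $v_\omega$ satisfies
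\[
 d(F_K,g)\le R:=2r+5M/\xi^6=O(\xi^{-16}/\rho).
\]
Finally $\sum_\omega v_\omega^2/a^+\le1$ pointwise, so~\eqref{eq:near} gives $\Prob_K[d(F_K,g)\le R]\ge\acc(F)-O(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $k\ge\xi^{-2}$, since otherwise $r\ge k$. Let $h'=\min(h,\lfloor\xi^2k\rfloor)$. Then $\rho\xi^2/2\le h'/k\le\xi^2$. Lemma~\ref{lem:lc}(d) and Theorem~\ref{thm:small-rho} for the $(k,h')$ test give
\[
 \acc_h(F)\le\rho+(1-\rho)\agr_R(F)+O(\xi),\qquad R=O(\xi^{-18}/\rho).
\]
Rescaling $\xi$ by a constant completes the proof.
\end{proof}

\subsection{Sharpness}

Take the partition matroid with $k$ blocks, each a copy of $\{1,\dots,\ell\}$, where $\ell\ge2$. Let $F_K$ be the constant function whose value is the element of $K$ in the first block. The test accepts if $H$ meets that block, and otherwise accepts with probability $1/\ell$. So
\[
 \acc_h(F)=\rho+(1-\rho)/\ell.
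\]
Fix $g$ and $r<(k-1)/2$. The last $k-1$ elements of $K$ determine at most one constant within distance $r$ of $g$ on those elements. The first element equals that constant with probability $1/\ell$, so $\agr_r(F)\le1/\ell$. Thus the trade-off in Theorem~\ref{thm:main} is attained for every $\ell$. Letting $\ell$ grow shows that nothing follows from acceptance $\rho$.

For the number of errors, let $\rho\le1/4$ and $m=\lfloor1/(4\rho)\rfloor$. Start from a constant table, and in each $K$ replace the labels in the first $m$ blocks by a symbol private to $K$. The acceptance is at least $1-m\rho\ge3/4$. A global function can use the private symbols of at most $k\ell$ bases, so $\agr_{m-1}(F)\le k\ell^{1-k}$. Hence $r=\Omega(1/\rho)$ is necessary.

\section{Agreement with three queries}\label{sec:three}

\subsection{A theorem for arbitrary distributions}

Let $\mu$ be any distribution on $k$-sets, and let $k\ge6h$. Sample $K\sim\mu$ and uniform disjoint $h$-subsets $A,B\subset K$. Then sample $K_A\sim\mu_A$ and $K_B\sim\mu_B$ independently. The \emph{Z-test} accepts if $F_K$ agrees with $F_{K_A}$ on $A$ and with $F_{K_B}$ on $B$. Unlike in~\cite{IKW12,DL17}, the two tested sets are not complementary.

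For the analysis, also sample a uniform tuple $X=(x_1,\dots,x_h)$ of distinct elements of $K\setminus(A\cup B)$, and put $C=B\cup X$. Let $P$ be the law of $(K,A,B,X)$, and define
\[
 \iota=\ln\frac{P(A,C)}{P(A)P(C)}.
\]
Its mean is the mutual information $I(A;C)$.

\begin{thm}\label{thm:Z}
Let $J\ge0$, and let $\mathcal G$ be an event determined by $(K,A,B)$ on which $\Ex_P[\iota\mid K,A,B]\le J$. Let $\varepsilon>0$ be the probability that $\mathcal G$ holds and the Z-test accepts. Then some $g:V\to\Sigma$ satisfies
\[
 \Ex_K\exp\Bigl(-\frac h{2k}\,d(F_K,g)\Bigr)\ge\varepsilon^{13}e^{-J}.
\]
Consequently, for every $L\ge13\ln(1/\varepsilon)+J$, we have $\agr_{2(L+1)k/h}(F)\ge e^{-L}/2$.
\end{thm}

We decode by plurality from a consistent restriction, as in~\cite{IKW12}. We account for conditioning by relative entropy, as in parallel repetition~\cite{Raz98}. Letting the decoder depend on $X$ is what removes the need for expansion.

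Write $\Ent$ for Shannon entropy, in natural units. We use two standard inequalities. The first is
\begin{equation}\label{eq:DV}
 \Ex_\nu\Phi\le\KL(\nu\,\|\,\nu_0)+\ln\Ex_{\nu_0}e^\Phi,
\end{equation}
where $\Phi$ may be $-\infty$ off the support of $\nu$. The second is Hoeffding's~\cite{Hoe63}: if a uniform $h$-subset of an $n$-set meets a given $m$-set in $Z$ elements, then
\begin{equation}\label{eq:hoeffding}
 \Ex e^{sZ}\le\exp\bigl((e^s-1)hm/n\bigr)\qquad\text{for all real }s.
\end{equation}

\begin{proof}
Write $\sigma_A=F_K|_A$, $\sigma_B=F_K|_B$ and $D=\ln(1/\varepsilon)$. Let $\pi_A$ be the law of $F_{K'}|_A$ for $K'\sim\mu_A$, and define $\pi_B$ likewise. Let $\nu$ be the law of $(K,A,B,X)$ conditioned on $\mathcal G$ and acceptance. Its density with respect to $P$ is $\one_{\mathcal G}\pi_A(\sigma_A)\pi_B(\sigma_B)/\varepsilon$. Hence the nonnegative numbers
\[
 a=\Ex_\nu\ln\frac1{\pi_A(\sigma_A)},\qquad b=\Ex_\nu\ln\frac1{\pi_B(\sigma_B)},\qquad c=\KL(\nu\,\|\,P)
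\]
satisfy $a+b+c=D$. Below, unmarked expectations, entropies and informations refer to $\nu$. By Gibbs' inequality, $\Ent(\sigma_A\mid A)\le a$ and $\Ent(\sigma_B\mid B)\le b$.

\emph{Defining a global function.} Let $K'$ be an independent copy of $K$ given $(B,\sigma_B,X)$. Let $\nu_0$ be the law obtained by drawing $(K,B,X)$ from $P$ and then $K'\sim\mu_C$. By the chain rule, the divergence of the law of $(K,B,X,K')$ from $\nu_0$ is at most
\[
 c+\Ex\KL\bigl(\nu(K\mid B,\sigma_B,X)\,\|\,\mu_C\bigr)\le c+\bigl(c+\Ent(\sigma_B\mid B)\bigr)\le2D.
\]
Let $\Delta$ count the elements of $C$ on which $F_K$ and $F_{K'}$ differ. Under $\nu_0$, given $(K,K',C)$, the set $B$ is a uniform half of $C$. It avoids these elements with probability at most $2^{-\Delta}$. Under $\nu$ it always avoids them. Apply~\eqref{eq:DV} with $e^\Phi=2^\Delta\one_{F_K|_B=F_{K'}|_B}$ to get $\Ex\Delta\le2D/\ln2\le3D$. The entries of $X$ are exchangeable, so
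\[
 \Prob[F_K(x_h)\ne F_{K'}(x_h)]\le3D/h.
\]
Put $W=(B,\sigma_B,x_1,\dots,x_{h-1})$. Let $g_W(x)$ be the most likely value of $F_K(x_h)$ given $W$ and $x_h=x$, chosen arbitrarily if this condition has probability zero. The most likely value errs no more often than an independent copy does. Thus
\begin{equation}\label{eq:predict}
 \Prob[F_K(x_h)\ne g_W(x_h)]\le3D/h.
\end{equation}

\emph{Errors on $A$.} Let $K^-=K\setminus(B\cup\{x_1,\dots,x_{h-1}\})$, which has size $n=k-2h+1>4h$. Let $m$ and $Z$ count the disagreements of $F_K$ with $g_W$ on $K^-$ and on $A$, respectively. Given $(K,A,W)$, the element $x_h$ is uniform in $K^-\setminus A$. So~\eqref{eq:predict} gives $\Ex(m-Z)\le3Dn/h$. Under $P$, given $(K,W)$, the set $A$ is a uniform $h$-subset of $K^-$. By~\eqref{eq:hoeffding} and~\eqref{eq:DV},
\[
 \Ex Z\le c+(e-1)\frac hn\Ex m\le D+3(e-1)D+\frac{e-1}4\Ex Z.
\]
Therefore $\Ex Z\le11D$.

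\emph{Decoupling.} Draw $K''$ from the law of $K$ given $(A,\sigma_A)$, independently of everything else. Then $(K'',A)$ has the same law as $(K,A)$, and $Z$ also counts the disagreements of $F_{K''}$ with $g_W$ on $A$. We have
\[
 I(K'',A;W)=I(A,\sigma_A;W)\le a+b+I(A;B,X).
\]
Moreover,
\[
 I(A;B,X)\le\KL(\nu_{A,B,X}\,\|\,P_A\otimes P_{B,X})\le c+\Ex\iota\le c+J.
\]
The last step holds because $\nu$ is supported on $\mathcal G$ and does not change the law of $X$ given $(K,A,B)$. Hence the divergence of the law of $(K'',A,W)$ from the product $P_{K,A}\otimes\nu_W$ is at most $c+I(K'',A;W)\le2D+J$. By~\eqref{eq:DV}, the expectation of $e^{-Z}$ under this product is at least $e^{-13D-J}$.

Under the product, $K''\sim\mu$ is independent of $W$, and $A$ is a uniform $h$-subset of $K''$. By~\eqref{eq:hoeffding} with $s=-1$, the same expectation is at most $\Ex_W\Ex_{K\sim\mu}\exp(-h\,d(F_K,g_W)/2k)$. Some value of $W$ therefore gives the first assertion. The second follows because faces with more than $2(L+1)k/h$ errors contribute at most $e^{-L-1}$.
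\end{proof}

\subsection{Matroids, spin systems and the complete complex}

Information in this subsection refers to $P$. The negative part of $\iota$ has mean at most $1$, since $se^{-s}\le1$ for $s\ge0$. By Markov's inequality, for every $\mu$ the event
\begin{equation}\label{eq:G}
 \mathcal G=\bigl\{\Ex_P[\iota\mid K,A,B]\le J\bigr\},\qquad J=2I(A;C)+2,
\end{equation}
has probability at least $1/2$. It remains to bound $I(A;C)$.

\begin{lem}\label{lem:info}
If $\mu$ is log-concave, then $I(A;C)\le4h^2/k$. If instead $|V|\le qk$ and $\alpha_i\le\gamma/k$ for all $i\le k/2$, where $\gamma\ge2$, then $I(A;C)\le2q\gamma^2h^2/k$.
\end{lem}
\begin{proof}
Order $A$ and $C$ at random. By the chain rule, $I(A;C)$ is a sum of $2h^2$ terms. Each is an average, over links whose top faces have some size $n\ge k/2+1$, of the mutual information between two distinct random elements. This information is at most the corresponding $\chi^2$-divergence, which equals $\sum_{i\ge2}\lambda_i^2$. Here the $\lambda_i$ are the eigenvalues of the non-lazy walk on the elements of the link.

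Expanding $\Ex(\sum_xf(x))^2\ge0$, where $x$ runs over a top face of the link, shows that $\lambda_i\ge-1/(n-1)\ge-2/k$. The walk has trace zero, so $\sum_{i\ge2}\lambda_i=-1$. In the log-concave case all these eigenvalues are nonpositive, and so $\sum_{i\ge2}\lambda_i^2\le2/k$. In the second case the sum is at most $qk(\gamma/k)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Put $D=\ln(1/\varepsilon)\ge\ln2$ and $h=\lceil64D/\delta\rceil\le66D/\delta$. For $c=1/35000$, the assumption $D\le c\delta^2k$ gives $6h\le k$ and $8h^2/k\le D$. The test is the Z-test conditioned on the event~\eqref{eq:G}. By Lemma~\ref{lem:info}, $J\le D+2\le4D$.

If this test accepts with probability at least $\varepsilon$, then $\mathcal G$ and acceptance hold together with probability at least $\varepsilon/2\ge\varepsilon^2$. Apply Theorem~\ref{thm:Z} with $L=30D$. We have $2(L+1)k/h\le\delta k$ and $e^{-L}/2\ge\varepsilon^{31}$.
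\end{proof}

By the second half of Lemma~\ref{lem:info}, the same proof applies to spectrally independent spin systems with $q$ spins, with $c$ depending on $q$ and $\gamma$.

In some cases no conditioning is needed. Suppose that $p(T\cup T')\le p(T)p(T')$ for all disjoint $T,T'$, as holds for spanning trees and all strongly Rayleigh measures~\cite{BBL09}. Then, pointwise,
\[
 \iota\le\ln\frac{\binom k{2h}}{\binom{k-h}{2h}}\le\frac{4h^2}k,
\]
so we may take $\mathcal G$ to be the whole space. On the complete complex, $\iota$ equals the middle expression with $|V|$ in place of $k$. This allows $h$ to be proportional to $k$.

\begin{cor}
Let $\mu$ be uniform on the $k$-subsets of $V$, where $k\ge6$ and $|V|\ge k^2$, and let $h=\lfloor k/6\rfloor$. If the Z-test accepts with probability $\varepsilon>0$, then $\agr_r(F)\ge\varepsilon^{13}/6$ for some $r=O(\log(2/\varepsilon))$.
\end{cor}
\begin{proof}
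Here $\iota\le4h^2/|V|\le1$. Apply Theorem~\ref{thm:Z} with $J=1$ and $\mathcal G$ the whole space.
\end{proof}

\end{document}
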